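\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,geometry}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qlb}{\overline{\mathbb{Q}}_\ell}
\newcommand{\GalQ}{\mathrm{Gal}_{\mathbb{Q}}}
\newcommand{\GSpin}{\mathrm{GSpin}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\spin}{\mathrm{spin}}
\newcommand{\Std}{\mathrm{Std}}
\newcommand{\simi}{\mathrm{sim}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\IH}{\mathrm{IH}}
\newcommand{\sesi}{\mathrm{ss}}
\newcommand{\unr}{\mathrm{unr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Gbf}{\mathbf{G}}
\newcommand{\Tbf}{\mathbf{T}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Tc}{\mathcal{T}}
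\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Hs}{\mathsf{H}}
\newcommand{\ts}{\mathsf{t}}
\newcommand{\ol}{\overline}

\newtheorem{theo}{Theorem}[subsection]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem{theointro}{Theorem}
\numberwithin{equation}{subsection}

\title{Spin Galois representations for level one\\ Siegel modular forms of arbitrary weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In his computation of the Euler characteristic of local systems on \(\Ac_n\), Taïbi attached \(\GSpin_{2n+1}\)-valued \(\ell\)-adic Galois representations to level one Siegel eigenforms of weight \(k_1\geq\dots\geq k_n\geq n+1\).
We remove the condition on the weight.
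More generally we treat all level one cuspidal representations for \(\mathbf{PGSp}_{2n}\) contributing to coherent cohomology, in any weight and degree.
The Galois representations are crystalline at \(\ell\), with no assumption on the Satake parameter at \(\ell\), and they match the Satake parameters at every prime, \(\ell\) included.
We also determine the crystalline Frobenius on the intersection cohomology of the minimal compactification of \(\Ac_n\), and remove the regularity condition from Taïbi's theorem on even orthogonal parameters.
\end{abstract}

\section{Introduction}

Fix an integer \(n\geq1\), a prime \(\ell\) and an isomorphism \(\C\simeq\Qlb\), and put \(N=n(n+1)/2\).
Let \(\Ac_n\) be the moduli stack of principally polarized abelian varieties of dimension \(n\).
Taïbi \cite{T} expressed the Euler characteristics of the automorphic local systems on \(\Ac_n\) through Galois representations attached to level one automorphic representations.
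His main results on these Galois representations \cite[Theorems 2, 4, 5 and 6]{T} have three limitations.
The infinitesimal character has to be regular, Frobenius is described only at primes \(p\neq\ell\), and some even orthogonal parameters are excluded.
The goal of this paper is to go past these limitations, the first being the most serious.

\subsection{Siegel modular forms of arbitrary weight}

A cuspidal Siegel eigenform \(f\) of level one has Satake parameters \(c_p^{\mathrm{arith}}(f)\) in \(\GSpin_{2n+1}(\C)\).
As in \cite[\S1.1]{T} they are normalized to have similitude factor \(p^{\sum_ik_i-N}\).

\begin{theointro}[Corollary \ref{cor:siegel}]\label{thm:A}
Let \(k_1\geq\dots\geq k_n\) be any integers and let \(f\in S_{\underline k}(\mathbf{Sp}_{2n}(\Z))\) be an eigenform.
There is a continuous semisimple morphism \(\rho_f:\GalQ\to\GSpin_{2n+1}(\Qlb)\) with the following properties.
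\begin{enumerate}
\item At every prime \(p\neq\ell\) it is unramified, and \(\rho_f(\Frob_p)^{\sesi}\in c_p^{\mathrm{arith}}(f)\).
\item It is crystalline at \(\ell\), and the semisimple part of the crystalline Frobenius lies in \(c_\ell^{\mathrm{arith}}(f)\).
The Hodge--Tate weights of \(\spin\circ\rho_f\) are the sums \(\sum_{i\in S}(k_i-i)\) for \(S\subset\{1,\dots,n\}\).
\item Up to conjugation it is the only continuous semisimple morphism satisfying the first property at almost all primes.
\end{enumerate}
\end{theointro}

For \(k_n\geq n+1\) this is \cite[Theorem 2]{T}, apart from the description of the crystalline Frobenius.
Kret and Shin \cite{KS} had earlier treated cohomological representations with a Steinberg component.
For \(k_n\leq n\) the infinitesimal character is singular, and \(f\) does not contribute to the cohomology of a local system.
In such weights Galois representations were obtained by congruences, by Taylor \cite{Tay} in genus two and, for the \((2n+1)\)-dimensional representation, by Goldring and Koskivirta \cite{GK} and Pilloni and Stroh \cite{PS}.
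An \(\ell\)-adic limit of crystalline representations need not be crystalline, so these constructions do not give the second property.
The closest earlier results at \(\ell\) that we know of are those of Jorza \cite{Jor} and Mok \cite{Mok} in genus two, and of Boxer and Pilloni \cite{BP} for weakly regular representations of general linear groups.
To conclude that the representation is crystalline they all assume that the Satake parameter at \(\ell\) has distinct eigenvalues.

\subsection{Coherent cohomology}

Call a cuspidal automorphic representation \(\pi\) for \(\mathbf{PGSp}_{2n}\) \emph{coherent} if \(\pi_\infty\) has non-zero \((\mathfrak p,K_\infty)\)-cohomology with coefficients in some algebraic representation of the Siegel Levi subgroup \cite{Har}.
These are the cuspidal representations which contribute to the cohomology of automorphic vector bundles.
They include the representations generated by holomorphic cusp forms, and those for which \(\pi_\infty\) is a discrete series or a non-degenerate limit of discrete series.
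Our main result is the following.

\begin{theointro}[Theorem \ref{thm:main}]\label{thm:B}
Let \(\pi\) be a level one coherent cuspidal automorphic representation for \(\mathbf{PGSp}_{2n}\), with Satake parameters \(c_p(\pi)\) in \(\Spin_{2n+1}(\C)\) and infinitesimal character \(\tau\).
There is a continuous semisimple morphism \(\rho_\pi:\GalQ\to\GSpin_{2n+1}(\Qlb)\), unique up to conjugation, with the following properties.
It is unramified away from \(\ell\) and crystalline at \(\ell\), with Hodge--Tate cocharacter \(N/2+\tau\).
For every prime \(p\), including \(p=\ell\), the semisimple part of its Frobenius at \(p\) lies in \(p^{N/2}c_p(\pi)\).
\end{theointro}

\subsection{Intersection cohomology and even orthogonal parameters}

We also complete the results of \cite{T} in regular weight.

\begin{theointro}[Proposition \ref{pro:cris} and Theorem \ref{thm:even}]\label{thm:C}
\leavevmode
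\begin{enumerate}
\item The formula of \cite[Theorem 4]{T} for Frobenius at \(p\) on the intersection cohomology of the minimal compactification of \(\Ac_n\) also gives, for \(p=\ell\), the eigenvalues of the crystalline Frobenius.
\item The conclusions of \cite[Theorem 6]{T} hold for every level one even orthogonal parameter \(\pi[d]\) whose infinitesimal character has distinct integral eigenvalues.
\end{enumerate}
\end{theointro}

In particular every factor in the tensor product decomposition of intersection cohomology \cite[\S7.1]{T} is obtained from a \(\GSpin\)-valued Galois representation, as expected in \cite[\S4.7]{T}.

\subsection{Strategy}

We deform \(\pi\) in the \(\ell\)-adic families of Boxer and Pilloni, in which points covered by \cite{T} are dense.
Three further steps are needed.
\begin{enumerate}
\item All the Galois representations involved factor through a \emph{connected} pro-algebraic group (Section \ref{sec:tannaka}).
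On such a group a \(\GSpin\)-valued pseudocharacter is determined by traces, so it can be interpolated.
This is a Galois counterpart of the connectedness of the conjectural Langlands group of \(\Z\) \cite[Appendix B]{CR}.
\item The projector onto the highest weight line of the spin representation becomes a regular function once multiplied by the Weyl denominator (Section \ref{sec:spin}).
This turns the triangulation of the family into an identity in the Hecke algebra.
We specialize that identity to the possibly non-reduced algebra acting on the Iwahori invariants of \(\pi_\ell\) (Section \ref{sec:families}).
The idea of exploiting this non-reducedness comes from the doubling method in weight one \cite{Wie,CS}, and that of inverting \(\ts\) in \((\varphi,\Gamma)\)-modules from \cite{BHS}.
\item The identity would prove crystallineness directly if \(\pi_\ell\) were generic.
In general we combine it with Arthur's classification and the bounds of Jacquet and Shalika (Section \ref{sec:cris}).
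\end{enumerate}

\subsection{Disclaimer}

We use \cite{T} and Arthur's classification \cite{Art}.
Our results therefore depend on the weighted fundamental lemma in the same way as those of \cite{T}; see the end of the introduction there.
We prove nothing about purity in singular weight, and we do not treat higher level.

\section{Notations and conventions}

\subsection{Galois representations}

We write \(k\) for \(\Qlb\), identified with \(\C\), and \(|\cdot|\) for its \emph{complex} absolute value.
Frobenius elements are geometric, \(\chi\) is the cyclotomic character, and \(\chi^{-1}\) has Hodge--Tate weight \(1\).
A representation of \(\GalQ\) has \emph{conductor one} if it is unramified away from \(\ell\) and crystalline at \(\ell\).

\subsection{Reductive groups}\label{sec:groups}

Let \(\Gbf=\mathbf{PGSp}_{2n}\), with diagonal torus \(\Tbf\) and half sum of positive roots \(\varrho\).
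Let \(\Gc=\GSpin_{2n+1}\) over \(k\), with maximal torus \(\Tc\), Weyl group \(W\) and similitude character \(\simi\).
The torus \(\Tc\cap\Spin_{2n+1}\) is dual to \(\Tbf\), so a character \(\lambda\) of \(\Tc\) defines a cocharacter of \(\Tbf\), also written \(\lambda\).
The weights of \(\Std\) are \(0\) and the \(\pm e_i\), and the roots are the \(\pm e_i\) and \(\pm e_i\pm e_j\) (\(i\neq j\)).
The weights of \(\spin\) have multiplicity one and form a single orbit \(W\mu\), with \(\mu\) dominant.
They restrict to \(\frac12\sum_i\pm e_i\) on \(\Tc\cap\Spin_{2n+1}\).
The algebra \(\Oc(\Gc)^{\Gc}=\Oc(\Tc)^W\) is generated by \(\simi^{\pm1}\), \(\tr\spin\) and the functions \(g\mapsto\tr\Std(g^j)\).

For \(\tau\in\varrho+X^*(\Tbf)\) put \(\tau_i=\langle e_i,\tau\rangle\).
We regard \(N/2\pm\tau\) as cocharacters of \(\Tc\), where \(N/2\) stands for this multiple of the central cocharacter.
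They are conjugate under \(W\).

\begin{defi}\label{def:assoc}
Let \(\pi\) be a level one automorphic representation for \(\Gbf\) with infinitesimal character \(\tau\in\varrho+X^*(\Tbf)\).
A continuous semisimple morphism \(\GalQ\to\Gc(k)\) is \emph{associated to} \(\pi\) if it has conductor one, Hodge--Tate cocharacter \(N/2+\tau\), and if for every \(p\) the semisimple part of its Frobenius at \(p\) (crystalline for \(p=\ell\)) lies in \(p^{N/2}c_p(\pi)\).
\end{defi}

\section{A connected Galois group}\label{sec:tannaka}

Throughout this section \(B\) is a complete Noetherian local \(k\)-algebra with residue field \(k\).
A \(B\)-valued function on the \(k\)-points of an affine scheme is called \emph{regular} if it is a regular function modulo each power of the maximal ideal.
Torsors under affine group schemes over \(k\) are trivial \cite{Wib}.
Thus any two fibre functors over \(k\) are isomorphic, and quotient maps of such groups are surjective on \(k\)-points.

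\subsection{Two Tannakian groups}

Let \(\Rc\) be the Robba ring with coefficients in \(k\) and \(\ts\in\Rc\) Fontaine's element.
Let \(\unr(a)\) be the unramified character of \(\Q_\ell^\times\) sending \(\ell\) to \(a\).
The \((\varphi,\Gamma)\)-module \(\Rc(x^j\unr(a))\) is crystalline, with Frobenius \(a\) and Hodge--Tate weight \(-j\).
After inverting \(\ts\) it no longer depends on \(j\in\Z\).

Let \(\mathcal C\) be the category of \((\varphi,\Gamma)\)-modules over \(\Rc[1/\ts]\) which are successive extensions of objects \(\Rc(\unr(a))[1/\ts]\).
It is a Tannakian category over \(k\), with fibre functor \(D_{\mathrm{pdR}}\circ W_{\mathrm{dR}}\) \cite[\S\S3.1 and 3.3]{BHS}.
Let \(\Hs\) be its group.
The objects generated by their \(\Gamma\)-invariants form a Tannakian subcategory, equivalent to that of vector spaces with an automorphism \(\varphi\).
It corresponds to a quotient \(\Hs/\Hs_0\).
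Since it contains all simple objects, \(\Hs_0\) is pro-unipotent.
We fix \(s\in\Hs(k)\) lifting \(\varphi\).

Let \(\Pi\) be the Tannakian group of the category of continuous representations \(V\) of \(\GalQ\) over \(k\) which are unramified away from \(\ell\) and satisfy \(D_{\mathrm{rig}}(V)[1/\ts]\in\mathcal C\).
The conjugates of the \(\Frob_p\), \(p\neq\ell\), are Zariski dense in \(\Pi\).
An isomorphism of fibre functors gives a morphism \(\Hs\to\Pi\), which we keep implicit.
Berger's formula \(D_{\mathrm{cris}}(V)=D_{\mathrm{rig}}(V)[1/\ts]^\Gamma\) \cite{Ber} shows that
\begin{equation}\label{eq:criterion}
V\text{ is crystalline at }\ell\iff\Hs_0\text{ acts trivially on }V,
\end{equation}
and that \(s\) then acts as the crystalline Frobenius.
We therefore write \(\Frob_\ell\) for the image of \(s\) in \(\Pi(k)\).

\begin{lemm}\label{lem:conn}
The group \(\Pi\) is connected, so \(\Oc(\Pi)\) is a domain.
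\end{lemm}
\begin{proof}
The connected group \(\Hs_0\) acts trivially on a representation of \(\Pi\) with finite image.
Such a representation is crystalline with finite image, hence unramified at \(\ell\).
It is then trivial by Minkowski's theorem.
\end{proof}

Let \(\delta:\Q_\ell^\times\to B^\times\) be a continuous character whose reduction has the form \(x^j\unr(a)\).
For each Artinian quotient \(B'\) of \(B\), the module \(\Rc_{B'}(\delta)[1/\ts]\) is an object of \(\mathcal C\) whose fibre is free of rank one over \(B'\).
This defines a regular character \(\delta^{\Hs}:\Hs(k)\to B^\times\), multiplicative in \(\delta\) and functorial in \(B\).
It is trivial on \(\Hs_0\) if and only if \(\delta=x^j\unr(b)\) for some \(b\in B^\times\), and then \(\delta^{\Hs}(s)=b\).
Indeed triviality on \(\Hs_0\) forces the Sen operator to be semisimple, so that \(\delta\) has weight \(j\).

\subsection{Traces and pseudocharacters}

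Put \(\Oc_m=\Oc(\Gc^m)^{\Gc}\).
Let \(\Oc_m^{\mathrm{tr}}\) be the subalgebra generated by the traces of words in \(g_1^{\pm1},\dots,g_m^{\pm1}\), in the three representations \(r=\spin,\Std,\simi\).
A \emph{trace datum} over \(B\) consists of three regular functions \(T_r:\Pi(k)\to B\) satisfying every polynomial identity which holds between traces of words on \(\Gc\).
It defines a morphism \(\Theta_\gamma:\Oc_m^{\mathrm{tr}}\to B\) for each \(\gamma\in\Pi(k)^m\).
A \emph{pseudocharacter}, in the sense of V.~Lafforgue, is a family of morphisms \(\Theta_\gamma:\Oc_m\to B\) compatible with substitution of words.

\begin{lemm}\label{lem:pseudo}
A trace datum extends uniquely to a pseudocharacter.
For \(f\in\Oc_m\) the function \(\gamma\mapsto\Theta_\gamma(f)\) is regular.
\end{lemm}
\begin{proof}
We have \(\Gc/\{\pm1\}=\SO_{2n+1}\times\GL_1\).
By Procesi's theorem \cite{Pro}, an invariant function which is even in every variable lies in the trace subalgebra.
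Suppose that \(f\in\Oc_m\) is odd in \(g_i\) for \(i\in S\) and even in the other variables.
Then \(f\prod_{i\in S}\bigl(\tr\spin(g_0)\tr\spin(g_0g_i)\bigr)\) is even in each of \(g_0,\dots,g_m\).
Hence
\[ \Oc_m\subset\Oc_{m+1}^{\mathrm{tr}}[1/D],\qquad D=\tr\spin(g_0)\prod_{i=1}^m\tr\spin(g_0g_i). \]
Let \(\gamma\in\Pi(k)^m\).
Since \(T_\spin(1)=2^n\) and \(\Pi\) is irreducible, there is \(\gamma_0\in\Pi(k)\) such that \(\Theta_{\gamma_0,\gamma}(D)\) is a unit.
Any extension must be given on \(\Oc_m\) by the localization of \(\Theta_{\gamma_0,\gamma}\), and we take this as the definition.
Two choices \(\gamma_0,\gamma_0'\) give the same result, because both are computed by a localization of \(\Theta_{\gamma_0,\gamma_0',\gamma}\).
To check compatibility with a substitution, choose one \(\gamma_0\) suitable for both tuples.
Regularity is local in \(\gamma\) and is visible on the definition.
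\end{proof}

Over an algebraically closed field, pseudocharacters correspond bijectively to conjugacy classes of semisimple morphisms \cite[Theorem 4.5]{BHKT}.
A semisimple representation of \(\Pi(k)\) with regular trace is algebraic, and \(\spin\) is faithful.
We obtain the following.

\begin{coro}\label{cor:traces}
Trace data over \(k\) correspond bijectively to conjugacy classes of semisimple morphisms \(\Pi\to\Gc\).
\end{coro}

\section{Regular weight}

\subsection{The crystalline Frobenius on intersection cohomology}

We first recall \cite[Theorem 4.7.2 and \S4.8]{T}.
Let \(\psi=\psi_0\oplus\dots\oplus\psi_r\), with \(\psi_i=\pi_i[d_i]\) and \(\psi_0\) odd-dimensional, be a level one Arthur parameter for \(\mathbf{Sp}_{2n}\) whose infinitesimal character is given by integers \(\tau_1>\dots>\tau_n>0\).
Write \(c_p(\psi_i)\) for the classes in spin groups denoted by \(c_{p,\mathrm{sc}}(\psi_i)\) in \cite[\S3.4]{T}.
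The Euler characteristic of the intersection cohomology with infinitesimal character \(\tau\) is \(\sum_\psi\pm\,\sigma_\psi^{\IH}\otimes\chi_\psi\).
Here the signs do not depend on \(\ell\), and the \(\chi_\psi\) are Hecke characters which remain distinct after discarding finitely many primes.
The representation \(\sigma_\psi^{\IH}\) has conductor one, and for \(p\neq\ell\) the eigenvalues of \(\sigma_\psi^{\IH}(\Frob_p)\) are those of
\begin{equation}\label{eq:IH}
p^{N/2}\,\spin(c_p(\psi_0))\otimes\bigotimes_{i=1}^r\spin^{u_i}(c_p(\psi_i)),
\end{equation}
where
\begin{equation}\label{eq:signs}
u_i=(-1)^{N_i}\prod_{j:\,d_j\not\equiv d_i\bmod 2}\epsilon(1/2,\pi_i\times\pi_j)^{\min(d_i,d_j)}
\end{equation}
and \(N_i\) is the number of even indices \(a\) such that \(\tau_a\) comes from \(\psi_i\).

\begin{prop}\label{pro:cris}
The eigenvalues of \(\sigma_\psi^{\IH}(\Frob_\ell)\) are those of \eqref{eq:IH} for \(p=\ell\).
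\end{prop}

The method is that of Katz and Messing \cite{KM}; see \cite{Urb} for genus two.

\begin{proof}
Choose a prime \(\ell'\neq\ell\) and an integer \(M\geq3\) prime to \(\ell\).
Let \(V\) be a representation of \(\mathbf{GSp}_{2n}\) over \(\Q\), let \(T\) be a rational Hecke operator away from \(M\ell\ell'\), and let \(m\geq0\).
We claim that
\begin{equation}\label{eq:KM}
\tr\bigl(T\varphi^m\mid D_{\mathrm{cris}}\,e_c(\Ac_n,V_{\Q_\ell})\bigr)=\tr\bigl(T\,\Frob_\ell^m\mid e_c(\Ac_n,V_{\Q_{\ell'}})\bigr)\in\Q,
\end{equation}
where on the right \(\Frob_\ell\) is the usual Frobenius element.
By \cite[Theorem 8.2.4]{T}, the Euler characteristic of intersection cohomology is a signed sum of representations induced from such Euler characteristics in genus at most \(n\), tensored with rational Hecke modules on which \(\GalQ\) acts trivially.
That formula is the same for \(\ell\) and \(\ell'\).
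So \eqref{eq:KM} implies the same equality for intersection cohomology.
The proposition then follows from \eqref{eq:IH} for \(\ell'\) and the linear independence of the \(\chi_\psi\).

By duality it suffices to prove \eqref{eq:KM} for ordinary cohomology.
By additivity and twisting we may assume that \(V\) is a Schur functor of degree \(a\) applied to the dual of the standard representation, and that \(T\) is given by isogenies.
Let \(Y\) be the \(a\)-fold fibre power of the universal abelian scheme in principal level \(M\).
Compose \(T\) with the average over \(\mathbf{GSp}_{2n}(\Z/M\Z)\), a Young idempotent, and a polynomial in the multiplications by \(2\) on the \(a\) factors which selects degree one in each factor.
This gives a rational combination \(\Xi\) of finite correspondences on \(Y\).
By the Leray spectral sequence it is enough to prove the equality for \(\Xi\) acting on the Euler characteristic of \(Y\).

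The scheme \(Y\) is the complement of a relative strict normal crossings divisor in a smooth projective scheme over \(\Z_{(\ell)}\) \cite{Lan}.
Let \(Y^{(j)}\) be the disjoint union of the \(j\)-fold intersections of its components.
Weight spectral sequences are functorial on Voevodsky motives \cite[Theorem 2.4.2 and \S6.5]{Bon}.
Thus there are algebraic correspondences \(\Xi_j\) on \(Y^{(j)}_\Q\), the same for \(\ell\) and \(\ell'\), which induce an endomorphism of the weight spectral sequence of \(Y\) abutting to \(\Xi\).
We are reduced to the pairs \((Y^{(j)},\Xi_j)\).
By the crystalline comparison theorem and the Lefschetz formulas, both traces then equal the intersection number of the specialization of \(\Xi_j\) with the graph of the \(m\)-th power of Frobenius.
\end{proof}

\subsection{Very regular infinitesimal characters}

Call \(\tau\in\varrho+X^*(\Tbf)\) \emph{very regular} if \(\tau_n\geq10\) and \(\tau_i-\tau_{i+1}\geq5\) for all \(i<n\).
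Away from \(\ell\) the next statement is contained in \cite[Theorems 5 and 6]{T}.
We give a proof which treats all primes together.

\begin{prop}\label{pro:regular}
A level one discrete automorphic representation \(\pi\) for \(\Gbf\) with very regular infinitesimal character \(\tau\) has an associated Galois representation.
\end{prop}
\begin{proof}
By \cite[\S3.4]{T} the classes \(c_p(\pi)\) come from a parameter \(\psi\), and all \(d_i\) equal \(1\) because \(\tau\) is very regular.
By \cite[Theorem 5.2.1 and Proposition 5.1.1]{T}, the \(\SO_{2n+1}\)-valued representation attached to \(\psi\) has a lift \(\rho\) to \(\Gc\) of conductor one and Hodge--Tate cocharacter \(N/2+\tau\).
For all \(p\) we have \(\rho(\Frob_p)^{\sesi}\in\pm p^{N/2}c_p(\pi)\); for \(p=\ell\) this uses \cite[Theorems 3.2.3 and 4.2]{CH}.
By Section \ref{sec:groups} it remains to compare traces in \(\spin\).

We will find a rational function \(f\) on \(\Pi\), defined at \(1\) and at the conjugates of every \(\Frob_p\), whose values there are \(2^n\) and \(p^{N/2}\tr\spin(c_p(\pi))\) respectively.
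Then \(f^2=(\tr\spin\circ\rho)^2\) by density.
Lemma \ref{lem:conn} and evaluation at \(1\) give \(f=\tr\spin\circ\rho\), as required.

We have
\[ \tr\spin(c_p(\pi))=\tr\spin(c_p(\pi_0))\prod_{i=1}^r(\tr\spin^++\tr\spin^-)(c_p(\pi_i)). \]
Up to a power of \(p^{1/2}\), the first factor is the trace of \(\sigma_{\pi_0}^{\IH}(\Frob_p)\).
Let \(i\geq1\), let \(4m\) be the dimension of \(\pi_i\), and let \(v_1>v_2\) be its two largest weights.
Put \(\epsilon=(-1)^m\).
By \eqref{eq:IH}, \eqref{eq:signs} and Proposition \ref{pro:cris}, a Tate twist of \(\sigma_{1\oplus\pi_i}^{\IH}\) has trace \(p^{m/2}\tr\spin^\epsilon(c_p(\pi_i))\) at every \(\Frob_p\).

Now choose an odd integer \(j\) with \(v_1>j>j-1>v_2\), and a level one elliptic cuspidal eigenform \(g\) of weight \(2j\).
Then \(\epsilon(1/2,g)=-1\).
Also \(\epsilon(1/2,\pi_i\times g)=-1\), because exactly one weight of \(\pi_i\) exceeds \(j-1/2\) \cite[\S3.9]{CR}.
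For the parameter \(1\oplus\pi_i\oplus g[2]\), the signs \eqref{eq:signs} are therefore \(-\epsilon\) for \(\pi_i\) and \(-1\) for \(g[2]\).
The eigenvalues of \(\spin^-(c_p(g[2]))\) are \(p^{\pm1/2}\) \cite[\S6.2]{T}.
So a Tate twist of \(\sigma_{1\oplus\pi_i\oplus g[2]}^{\IH}\) has trace \((1+p)\,p^{m/2}\tr\spin^{-\epsilon}(c_p(\pi_i))\) at every \(\Frob_p\).

Divide this second trace by \(1+\chi^{-1}\) and add it to the first.
Take the product of these sums over \(i\), and multiply by \(\tr\sigma_{\pi_0}^{\IH}\).
Replacing \(n\) by \(n+2m\) changes \(N\) by \(m\) modulo \(2\), so the result is the desired \(f\) up to an integral power of \(\chi\).
\end{proof}

\section{The spin representation and Iwahori invariants}\label{sec:spin}

\subsection{Covariants}

Choose \(\lambda_0\in X^*(\Tc)\) pairing to \(1\) with every simple coroot.
Put \(\Delta=\lambda_0\prod_{\alpha>0}(1-\alpha^{-1})\) and \(\Tr(f)=\sum_{w\in W}w(f/\Delta)\).
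Since the derived group of \(\Gc\) is simply connected, \(\Oc(\Tc)\) is free over \(\Oc(\Tc)^W\) and the pairing \(\Tr(ff')\) is perfect \cite[\S1.6]{KL}.
Fix dual bases \((b_j)\) and \((b_j^\vee)\).

For \(t_0\in\Tc(k)\) let \(\mathfrak m\subset\Oc(\Tc)^W\) be its maximal ideal, and let \(A(t_0)\) be the local factor at \(t_0\) of the finite-dimensional algebra \(\Oc(\Tc)/\mathfrak m\Oc(\Tc)\).
Let \(\pr_\lambda\) be the projector of \(\spin\) onto the line of weight \(\lambda\).
Put \(e(t_0)=\sum_{\lambda\in W_{t_0}\mu}\pr_\lambda\), where \(W_{t_0}\) is the stabilizer of \(t_0\).

\begin{lemm}\label{lem:cov}
\leavevmode
\begin{enumerate}
\item For \(f\in\Oc(\Tc)\) there is a unique conjugation-equivariant morphism \(K_f:\Gc\to\operatorname{End}(\spin)\) such that \(K_f(t)=\sum_{w\in W}f(wt)\,\pr_{w^{-1}\mu}\) for \(t\in\Tc\).
The map \(f\mapsto K_f\) is \(\Oc(\Tc)^W\)-linear.
\item For \(t\in\Tc\) we have \(\sum_jb_j(t)K_{b_j^\vee}(t)=\Delta(t)\,\pr_\mu\).
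\item Let \(g\in\Gc(k)\) have semisimple part \(t_0\in\Tc(k)\), and let \(f\) lift the idempotent of \(\Oc(\Tc)/\mathfrak m\Oc(\Tc)\) which defines \(A(t_0)\).
Then \(K_f(g)\) is a non-zero multiple of \(e(t_0)\).
\end{enumerate}
\end{lemm}

The first point is a group version of a special case of Broer's restriction theorem \cite{Bro}.

\begin{proof}
1. The formula is equivariant under the normalizer of \(\Tc\), so it defines \(K_f\) on the regular semisimple locus.
As \(\Gc\) is smooth, it suffices to extend \(K_f\) in codimension one, that is, near an element \(g\) whose semisimple part \(t\in\Tc\) is killed by exactly one pair of roots \(\pm\alpha\).
Let \(L\) be the centralizer of \(t\).
The conjugation map \(\Gc\times L\to\Gc\) is smooth at \((1,g)\), so it suffices to extend \(K_f\) to \(L\).

Since \(\mu\) is minuscule, the irreducible constituents of \(\spin|_L\) have dimension one or two.
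On a one-dimensional constituent, \(K_f\) is given by an element of \(\Oc(\Tc)^{s_\alpha}=\Oc(L)^L\).
On a constituent with two weights \(\lambda\) and \(s_\alpha\lambda\), the restriction of \(K_f\) to \(\Tc\) has the form \(\operatorname{diag}(a,s_\alpha a)\).
The functions \(a'=(a-s_\alpha a)/(\lambda-s_\alpha\lambda)\) and \(a''=a-a'\lambda\) lie in \(\Oc(\Tc)^{s_\alpha}\).
So \(l\mapsto a''(l)+a'(l)\,\spin(l)\) is the required extension.

2. Evaluate the identity \(f=\sum_jb_j\Tr(b_j^\vee f)\) at a regular \(t\), for all \(f\).
This shows that \(\sum_jb_j(t)b_j^\vee(wt)\) is \(\Delta(t)\) for \(w=1\) and \(0\) otherwise.
The claim follows for regular \(t\), and then for all \(t\) by density.

3. Let \(Z\) be the centralizer of \(t_0\), a connected group with Weyl group \(W_{t_0}\).
The image and kernel of \(e(t_0)\) are \(Z\)-stable.
They are preserved by \(K_f(z)\) when \(z\) is \(Z\)-conjugate to an element of \(\Tc\), hence for all \(z\in Z\), and in particular by \(K_f(g)\).
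As \(t_0\) lies in the closure of the \(Z\)-conjugacy class of \(g\), the eigenvalues of \(K_f(g)\) on these two subspaces are those of
\[ K_f(t_0)=c\,e(t_0),\qquad c=\#(W_{t_0}\cap W_\mu). \]
The defining formula gives \(K_f^2=K_{f'}\) with \(f'=f\sum_{w\in W_\mu}w(f)\), and \(f'\equiv cf\) modulo \(\mathfrak m\).
So \(K_f(g)/c\) is idempotent, and it must equal \(e(t_0)\).
\end{proof}

\subsection{Unramified representations}

Let \(I\subset\Gbf(\Z_\ell)\) be the standard Iwahori subgroup.
We let \(\Oc(\Tc)\) act on the \(I\)-invariants of any smooth representation of \(\Gbf(\Q_\ell)\), a dominant character \(\lambda\) acting by \(\ell^{\langle\lambda,N/2-\varrho\rangle}[I\lambda(\ell)I]\).
For an unramified irreducible representation with Satake parameter \(c\), the systems of eigenvalues are points of \(\Tc\) in the class \(\ell^{N/2}c\).

Call \(t_0\in\Tc(k)\) \emph{good} if \(\alpha(t_0)\neq\ell^{-1}\) for every positive root \(\alpha\).
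Every \(W\)-orbit contains a good element, for instance one with \(|\alpha(t_0)|\geq1\) for all \(\alpha>0\).

\begin{lemm}\label{lem:mac}
Let \(\pi_\ell\) be an unramified irreducible representation with Satake parameter \(c\), and let \(t_0\in\ell^{N/2}c\) be good.
The annihilator of \(\pi_\ell^I\) in \(\Oc(\Tc)\) maps to zero in \(A(t_0)\).
\end{lemm}
\begin{proof}
Let \(v\) and \(v^\vee\) be non-zero spherical vectors in \(\pi_\ell\) and its contragredient, and put \(d=\lambda_0\prod_{\alpha>0}(1-\ell^{-1}\alpha^{-1})\).
Macdonald's formula \cite[Theorem 4.2]{Cas} says that, for a constant \(C\neq0\),
\[ \langle fv,v^\vee\rangle=C\,\Tr(fd)(t_0) \]
whenever \(f\) is a dominant character.
Dominant characters span every finite-dimensional quotient algebra of \(\Oc(\Tc)\), so this holds for all \(f\).
If \(f\) kills \(\pi_\ell^I\) then \(\Tr(ff'd)(t_0)=0\) for all \(f'\), whence \(fd\in\mathfrak m\Oc(\Tc)\).
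Since \(t_0\) is good, \(d\) is a unit in \(A(t_0)\).
\end{proof}

\section{\(\ell\)-adic families}\label{sec:families}

In this section and the next, \(\pi\) is a level one coherent cuspidal representation for \(\Gbf\), with infinitesimal character \(\tau\).
Let \(\Hc^\ell\) be the unramified Hecke algebra away from \(\ell\), and put \(\Hc=\Hc^\ell\otimes\Oc(\Tc)\).
We work in level \(K=I\times\prod_{p\neq\ell}\Gbf(\Z_p)\).
Cohomology in this level is defined by taking invariants under a finite group in a neat tame level.

\subsection{Higher Coleman theory}

Let \(\ol H^i(\kappa)\) be the interior coherent cohomology of weight \(\kappa\), that is, the image of the cohomology of the subcanonical extension in that of the canonical extension.
By \cite[Theorem 2.7]{Har} it embeds in a sum of spaces of \(K\)-invariants of discrete automorphic representations, and we can fix \(i\) and \(\kappa\) such that it contains \(\pi_f^K\).

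Let \(w\) be a Kostant representative for the Siegel Levi subgroup \(M\), of length \(l(w)\), and put \(\nu(w,\kappa)=-w^{-1}w_{0,M}(\kappa+\varrho)-\varrho\).
The representations contributing to \(\ol H^i(\kappa)\) have infinitesimal character \(\nu(w,\kappa)+\varrho\).
Boxer and Pilloni define finite slope cohomology groups \(H^\bullet_w(\kappa)\) and, for a character \(\nu\) of \(\Tbf(\Z_\ell)\), \(H^\bullet_{w,\mathrm{an}}(\nu)\).
Both have cuspidal variants, and a bar again denotes the image of the cuspidal variant.
The second group carries operators \(U_\lambda\), for \(\lambda\in X_*(\Tbf)\).
We use the following results \cite[Theorems 1.2.1 and 1.3.2, \S1.4 and \S6]{BP}.
\begin{itemize}
\item[(a)] There is a Hecke-equivariant spectral sequence with \(E_1^{a,b}=\bigoplus_{l(w)=a}H_w^{a+b}(\kappa)\), converging to classical cohomology, and a compatible one for cuspidal cohomology.
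\item[(b)] The groups \(H_w^j\) and \(H^j_{w,\mathrm{an}}\) vanish for \(j<l(w)\), and their cuspidal variants vanish for \(j>l(w)\).
\item[(c)] For \(\nu=\nu(w,\kappa)\) there is a map \(H_w^\bullet(\kappa)\to H^\bullet_{w,\mathrm{an}}(\nu)\), together with a cuspidal variant, under which \(\ell^{\langle\lambda,\nu\rangle}[I\lambda(\ell)I]\) corresponds to \(U_\lambda\).
It is the edge map of a BGG spectral sequence, so by (b) it is injective in degree \(l(w)\).
\item[(d)] Fix a bound on the slope.
Over a small enough ball \(\operatorname{Sp}\Lambda\) around a given weight, the bounded slope parts of \(H_{w,\mathrm{an}}^\bullet\) and of its cuspidal variant are computed by the fibres of perfect complexes of \(\Lambda\)-modules with Hecke action.
The integral Hecke operators away from \(\ell\) have integral eigenvalues.
\item[(e)] If \(\nu\) is algebraic, dominant and far enough from the walls in terms of the bound, these bounded slope parts are classical.
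\end{itemize}

For each \(w\) of length \(i\) put \(\nu_w=\nu(w,\kappa)\).
Choose a bound large enough to include the slopes occurring in \(\ol H^i(\kappa)\), and a ball \(\operatorname{Sp}\Lambda_w\) around \(\nu_w\) as in (d).
Let \(M_w\) be the image of the degree \(i\) cohomology of the cuspidal complex in that of the other complex.
Let \(R_w\subset\operatorname{End}_{\Lambda_w}(M_w)\) be the \(\Lambda_w\)-algebra generated by \(\Hc^\ell\) and the \(U_\lambda\).
For \(\lambda\in X^*(\Tc)\) define \(\delta_\lambda:\Q_\ell^\times\to R_w^\times\) by
\[ \delta_\lambda(\ell)=U_\lambda,\qquad \delta_\lambda(x)=\nu^{\mathrm{univ}}(\lambda(x))\,x^{\langle\lambda,\varrho-N/2\rangle}\quad(x\in\Z_\ell^\times). \]
In the fibre at an algebraic weight \(\nu\) we let \(\Oc(\Tc)\) act in the way dictated by (c).
In that fibre we then have
\begin{equation}\label{eq:delta}
\delta_\lambda=x^{\langle\lambda,\nu+\varrho-N/2\rangle}\,\unr(\lambda).
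\end{equation}

\begin{lemm}\label{lem:family}
\leavevmode
\begin{enumerate}
\item The \(\Hc\)-module \(\ol H^i(\kappa)\) is a subquotient of \(\bigoplus_{l(w)=i}M_w\otimes_{\Lambda_w,\nu_w}k\).
\item The algebra \(R_w\) is reduced, and finite and torsion-free over \(\Lambda_w\).
\item For every large \(C\) there is a Zariski dense set \(Z\subset\operatorname{Sp}R_w\) with the following property.
Each \(z\in Z\) has an algebraic weight \(\tau_z-\varrho\) with \(\tau_{z,a}>C+\sum_{b>a}\tau_{z,b}\) for all \(a\), and is a system of eigenvalues of \(\Hc\) in a level one discrete representation \(\pi_z\) of infinitesimal character \(\tau_z\).
\end{enumerate}
\end{lemm}
\begin{proof}
By (a) and (b), the map from cuspidal to ordinary cohomology in degree \(i\) factors through the map on \(E_\infty^{i,0}\).
So \(\ol H^i(\kappa)\) is a subquotient of \(\bigoplus_{l(w)=i}\ol H^i_w(\kappa)\), and \(\ol H^i_w(\kappa)\) embeds in \(\ol H^i_{w,\mathrm{an}}(\nu_w)\) by (c).
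By (b) the cuspidal complex can be placed in degrees \(\leq i\), so its \(H^i\) commutes with specialization.
The bounded slope part of \(\ol H^i_{w,\mathrm{an}}(\nu)\) is therefore a quotient of the fibre of \(M_w\) at \(\nu\).
This proves 1.
The other complex can be placed in degrees \(\geq i\), so \(M_w\) and \(R_w\) are torsion-free.

On a dense Zariski open subset of the ball, \(M_w\) is locally free and its fibres equal these bounded slope parts.
The algebraic weights in this subset which satisfy the inequalities of 3 are Zariski dense.
Let \(Z\) be their preimage, which is dense because \(R_w\) is finite and torsion-free.
For \(C\) large, (e) shows that the fibres at these weights are classical.
So \(z\in Z\) comes from a discrete representation \(\pi_z\) and an eigenvalue \(t_z\in\Tc(k)\) on \(\pi_{z,\ell}^I\).
As \(U_\lambda\) is a unit in an affinoid algebra, we have
\begin{equation}\label{eq:slopes}
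v_\ell(\lambda(t_z))=\langle\lambda,N/2-\tau_z\rangle+O(1)
\end{equation}
uniformly in \(z\).
For \(C\) large, \(t_z\) thus has trivial stabilizer in \(W\), and \(\alpha(t_z)\neq\ell^{\pm1}\) for every root \(\alpha\).
The corresponding principal series is irreducible \cite[\S3]{Cas}.
Hence \(\pi_{z,\ell}\) is unramified, and \(\Oc(\Tc)\) acts semisimply on its \(I\)-invariants.
It follows that a nilpotent element of \(R_w\) kills a dense set of fibres of \(M_w\), and so it is zero.
\end{proof}

\subsection{An identity in the Hecke algebra}

Fix \(w\), and let \(x\) be a \(k\)-point of \(X=\operatorname{Sp}R_w\) above \(\nu_w\).
Let \(\widehat R\) be the completed local ring at \(x\), with scalars extended to \(k\).
The characters \(\delta_\lambda^{\Hs}\) define a morphism \(t:\Hs(k)\to\Tc(\widehat R)\), by \(\lambda\circ t=\delta_\lambda^{\Hs}\).

Proposition \ref{pro:regular} gives a Galois representation \(\rho_z\) associated to \(\pi_z\) for each \(z\in Z\).
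By \cite[Proposition 7.1.1]{Che}, after shrinking the ball, the traces of the \(r\circ\rho_z\) interpolate to continuous functions \(T_r:\GalQ\to R_w\), for \(r=\spin,\Std,\simi\).
For \(p\neq\ell\), the element \(T_r(\Frob_p)\) is the image of an element of \(\Hc^\ell\) which depends only on \(r\) and \(p\).
Define \(F_j\in\Oc_2\) by
\[ F_j(g_1,g_2)=\tr\bigl(\spin(g_1)\,K_{b_j^\vee}(g_2)\bigr). \]

\begin{prop}\label{pro:identity}
The \(T_r\) extend to a trace datum over \(\widehat R\).
Its pseudocharacter \(\Theta\) satisfies \(\Theta_h(f)=f(t(h))\) for \(h\in\Hs(k)\) and \(f\in\Oc(\Tc)^W\).
For \(g\in\Pi(k)\) and \(u\in\Hs_0(k)\) we have
\begin{equation}\label{eq:identity}
\sum_jb_j(t(s))\Bigl(\Theta_{gu,s}(F_j)-\mu(t(u))\,\Theta_{g,s}(F_j)\Bigr)=0\quad\text{in }\widehat R.
\end{equation}
\end{prop}
\begin{proof}
Apply \cite[Lemma 7.8.11]{BC} to \(T_\spin\) and \(T_\Std\).
We get a proper, surjective, generically finite map \(X'\to X\), with \(X'\) reduced and each of its components dominating the ball.
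On \(X'\) there are locally free families \(V_r\) of Galois representations with traces \(T_r\), whose fibres are semisimple on a dense Zariski open subset.
The points of this subset lying above \(Z\) are Zariski dense.

At such a point, \(V_r\) is crystalline with Frobenius eigenvalues \(\lambda(t_z)\) and Hodge--Tate weights \(\langle\lambda,N/2-\tau_z\rangle\), where \(\lambda\) runs over the weights of \(r\).
Order these \(\lambda\) by increasing Hodge--Tate weight.
This order does not depend on \(z\), it starts with \(\mu\) for \(r=\spin\), and consecutive Hodge--Tate weights differ by more than \(C\).
For \(C\) large, \eqref{eq:slopes} and weak admissibility show that the eigenvalues are distinct and that this refinement is non-critical.
So the fibre is strictly trianguline, with parameters the \(\delta_\lambda\) in this order.

We now use global triangulation \cite[Corollary 6.3.10]{KPX}.
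After a proper birational modification of \(X'\), the module \(D_{\mathrm{rig}}(V_r)[1/\ts]\) has a filtration whose graded pieces are, locally on \(X'\), the \(\Rc_{X'}(\delta_\lambda)[1/\ts]\).
Let \(y\) be a \(k\)-point of \(X'\) above \(x\), with completed local ring \(\widehat\Oc_y\).
Then \(V_r\otimes\widehat\Oc_y\) is a limit of representations of \(\Pi\).
The action of \(\Hs(k)\) on it is triangular, with diagonal characters \(\lambda\circ t\).
For \(r=\spin\) there is a stable line on which \(\Hs(k)\) acts by \(\mu\circ t\).

Since \(X\) is reduced, the theorem on formal functions shows that \(\widehat R\to\prod_y\widehat\Oc_y\) is injective.
By Chevalley's lemma it is a closed topological embedding.
As \(\GalQ\) is Zariski dense in \(\Pi\), the traces of \(\Pi(k)\) on the \(V_r\otimes\widehat\Oc_y\) define regular functions with values in \(\widehat R\).
The required polynomial identities hold on \(\GalQ\) because they hold at the points of \(Z\), and so they hold on \(\Pi(k)\).
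We thus have a trace datum.
The equality \(\Theta_h(f)=f(t(h))\) holds for the generators of Section \ref{sec:groups} by triangularity, hence for all \(f\).

The rings \(\widehat\Oc_y\) are reduced, so it suffices to prove \eqref{eq:identity} in the quotient \(D\) of \(\widehat\Oc_y\) by a minimal prime.
For \(h\in s\Hs_0(k)\), let \(\Phi(h)\in D\) be the left-hand side of \eqref{eq:identity} with \(s\) replaced by \(h\).
It is a regular function of \(h\).

Suppose first that the weights of \(\spin\) take distinct values at \(t(h)\) in \(D\).
Over an algebraic closure \(\Omega\) of the fraction field of \(D\), the pseudocharacter comes from a morphism \(\Pi(k)\to\Gc(\Omega)\).
After conjugation, this morphism sends \(h\) to the regular element \(t(h)\).
Choose a polynomial \(P\) over \(\Omega\) with \(P(\spin(t(h)))=\pr_\mu\).
By Lemma \ref{lem:cov},
\[ \Phi(h)=\Delta(t(h))\;T_\spin\bigl(g\,(u-\mu(t(u)))\,P(h)\bigr), \]
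where \(T_\spin\) is extended linearly to the group algebra.
This trace can be computed in \(V_\spin\otimes\Omega\).
There \(P(h)\) projects onto the stable line, which is killed by \(u-\mu(t(u))\).
So \(\Phi(h)=0\).

Let \(\lambda\neq\lambda'\) be weights of \(\spin\).
The Sen weight of \(\delta_\lambda/\delta_{\lambda'}\) is a non-constant function on the ball.
It remains non-constant in \(D\), because every component of \(X'\) dominates the ball.
Hence \(\lambda\circ t\) and \(\lambda'\circ t\) differ on \(\Hs_0(k)\), and the function \(\lambda(t(h))-\lambda'(t(h))\) is not identically zero on \(s\Hs_0(k)\).
As \(s\Hs_0\) is irreducible, finitely many non-zero regular functions on it are simultaneously non-zero at some point.
So \(\Phi\) vanishes identically, and in particular \(\Phi(s)=0\).
\end{proof}

\subsection{Specialization}

\begin{prop}\label{pro:special}
There is a semisimple morphism \(\rho:\Pi\to\Gc\) with \(\rho(\Frob_p)^{\sesi}\in p^{N/2}c_p(\pi)\) for all \(p\), including \(\ell\), and whose Sen weights are given by \(N/2+\tau\).
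If \(\rho\) is conjugated so that \(t_0=\rho(s)^{\sesi}\) is a good element of \(\Tc(k)\), then in the representation \(\spin\circ\rho\) we have
\begin{equation}\label{eq:special}
\tr\bigl(g\,(u-1)\,e(t_0)\bigr)=0\qquad\text{for all }g\in\Pi(k),\ u\in\Hs_0(k).
\end{equation}
\end{prop}
\begin{proof}
Let \(t_0\in\ell^{N/2}c_\ell(\pi)\) be any good element.
Let \(\mathfrak n\) be the maximal ideal of \(\Hc\) defined by \(t_0\) and the \(c_p(\pi)\), \(p\neq\ell\).
By Lemma \ref{lem:mac} it lies in the support of \(\pi_f^K\).
By Lemma \ref{lem:family} it therefore defines a point \(x\) above \(\nu_w\), for \(w\) in a non-empty set.
For these \(w\) let \(B_w\) be the fibre of \(\widehat R\) at \(\nu_w\), and let \(B\) be the image of \(\Hc\) in \(\prod_wB_w\).
This is a finite-dimensional local algebra, and \(\Hc\) acts on \((\pi_f^K)_{\mathfrak n}\) through \(B\).
So Lemma \ref{lem:mac} gives a morphism
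\[ B\longrightarrow A(t_0) \]
which sends \(\Hc^\ell\) to scalars and is the natural map on \(\Oc(\Tc)\).

The trace data over the \(B_w\) combine to functions on \(\Pi(k)\) with values in \(\prod_wB_w\).
Their values at the \(\Frob_p\), \(p\neq\ell\), lie in \(B\) and map to scalars in \(A(t_0)\).
By density the same is true of all their values.
We obtain a trace datum over \(B\) whose image in \(A(t_0)\) is defined over \(k\).
By the uniqueness in Lemma \ref{lem:pseudo}, the pseudocharacters over \(B_w\), \(B\), \(A(t_0)\) and \(k\) are compatible.
Let \(\rho\) be the morphism given by Corollary \ref{cor:traces}.
Its traces, and hence its conjugacy class, do not depend on \(t_0\).
It has the required Frobenius classes at \(p\neq\ell\).
Its Sen weights are as stated because the Sen polynomials of the \(V_r\) interpolate those of the \(r\circ\rho_z\).

By \eqref{eq:delta}, in \(B_w\) we have \(t(u)=1\), and \(\lambda(t(s))\) is the image of \(\lambda\in\Oc(\Tc)\).
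Proposition \ref{pro:identity} first shows that \(\rho(s)^{\sesi}\) is conjugate to \(t_0\), and we may assume that they are equal.
Next, \eqref{eq:identity} holds in \(B\), and its image in \(A(t_0)\) reads
\[ \sum_jb_j\cdot\tr\bigl(g\,(u-1)\,K_{b_j^\vee}(\rho(s))\bigr)=0. \]
Multiply by the element \(f\) of Lemma \ref{lem:cov}.3, and apply \(\Tr\) modulo \(\mathfrak m\).
Since \(\sum_j\Tr(fb_j)\,b_j^\vee=f\), we get \(\tr\bigl(g(u-1)K_f(\rho(s))\bigr)=0\).
By Lemma \ref{lem:cov}.3 this is \eqref{eq:special}.
\end{proof}

\section{Crystallineness}\label{sec:cris}

Let \(\rho\) be as in Proposition \ref{pro:special}.
Let \(\Gc'\) be the image of \((\rho,\chi^{-1}):\Pi\to\Gc\times\GL_1\), a connected reductive group.
Let \(\Tc'\) be a maximal torus of \(\Gc'\) containing the semisimple part \(s'\) of the image of \(s\).
Denote the second projection by \(q\), so that \(q(s')=\ell\).

\subsection{Fixed vectors in the spin representation}

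Choose a maximal compact subgroup \(K'\) of \(\Gc'(\C)\) containing that of \(\Tc'(\C)\), and a maximal compact subgroup \(K''\) of \(\Gc(\C)\) containing the image of \(K'\).
After conjugating \(\rho\), we may assume that \(\Tc\) contains the image of \(\Tc'\) and is the complexification of a maximal torus of \(K''\).
Let \(t_0\in\Tc(k)\) be the image of \(s'\).

\begin{lemm}\label{lem:fixed}
Let \(F\) be a set containing exactly one element of each pair \(\pm e_i\).
Assume that \(|x(t_0)|>\ell^{-1}\) and \(|x(t_0)x'(t_0)|>\ell^{-1}\) for all distinct \(x,x'\in F\).
Then \(\rho(\Hs_0)\) fixes the vector \(v_F\) of weight \(\frac12\sum_{x\in F}x\) in \(\spin\).
\end{lemm}
\begin{proof}
Number the elements of \(F\) so that \(|x_1(t_0)|\geq\dots\geq|x_n(t_0)|\).
The roots \(x_a\) and \(x_a\pm x_b\), for \(a<b\), form a positive system for which \(t_0\) is good and \(v_F\) has highest weight.
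Apply Proposition \ref{pro:special} after conjugating by the normalizer of \(\Tc\).
We obtain \eqref{eq:special} for a sum \(e\) of weight projectors with \(ev_F=v_F\).

Choose a \(K''\)-invariant Hermitian inner product on \(\spin\).
Then \(e\) is an orthogonal projector.
The linear span of \(\spin(\rho(\Pi(k)))\) is also spanned by the image of \(K'\), so it is stable under adjoints.
Let \(u\in\Hs_0(k)\) and put \(Y=\spin(\rho(u))-1\).
In \eqref{eq:special} we may replace \(g\) by \(Y^*\), which gives \(\tr((Ye)^*(Ye))=0\).
Hence \(Ye=0\).
\end{proof}

\subsection{End of the proof}

Put \(J_0=(\ell^{-1/2},\ell^{1/2})\) and \(J_1=(1,\ell)\), two open intervals in \(\R\).

\begin{lemm}\label{lem:strings}
For every root \(\beta\) of \((\Gc',\Tc')\) there is a weight \(\eta\) of \(\Tc'\) in \(\Std\) with \(\langle\eta,\beta^\vee\rangle<0\), such that \(|\eta(s')|\) and \(|(\eta+\beta)(s')|\) both lie in \(J_0\) or both lie in \(J_1\).
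\end{lemm}
\begin{proof}
An \emph{\(a\)-string} of length \(d\) is a sequence \(y,ya,\dots,ya^{d-1}\).
Its \emph{marked term} is \(ya^{\lfloor d/2\rfloor}\).
By Arthur's classification (\cite{Art}, see \cite[Theorem 8.1.1]{CL}) there are level one unitary cuspidal representations \(\pi_j\) of general linear groups, and integers \(d_j\), such that for every \(p\)
\[ \Std(c_p(\pi))\sim\bigoplus_jc_p(\pi_j)\otimes\operatorname{diag}\bigl(p^{(1-d_j)/2},\dots,p^{(d_j-1)/2}\bigr). \]
The eigenvalues of \(\Std(c_p(\pi))\) thus form \(p\)-strings, whose list of lengths \(\underline d\) does not depend on \(p\).
The eigenvalues of \(c_\ell(\pi_j)\) have absolute value in \(J_0\) \cite[Corollary 2.5]{JS}.
So for \(p=\ell\), the marked term of a string has absolute value in \(J_0\) if the length is odd, and in \(J_1\) if it is even.

This decomposition at \(\ell\) is the only decomposition into \(\ell\)-strings with lengths \(\underline d\).
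To see this, call two strings \emph{linked} if their union is a string and neither contains the other.
The centres of linked strings differ by a factor of at least \(\ell\), so no two of our strings are linked.
A multiset has only one decomposition without linked strings: it consists of the maximal strings in the sets of elements of multiplicity \(\geq m\), for \(m\geq1\).
Replacing two linked strings by their union and intersection strictly increases the sum of the squares of the lengths.
Our decomposition is therefore the unique one maximizing this sum, which proves the claim.

For \(g\in\Gc'\), the condition that the eigenvalues of \(\Std(g)\) form \(q(g)\)-strings of lengths \(\underline d\) is closed, being given by the image of a finite morphism.
It holds at Frobenius elements, hence on all of \(\Gc'\).
Applying it at the generic point of \(\Tc'\), we decompose the weights of \(\Tc'\) in \(\Std\) into \(q\)-strings of lengths \(\underline d\).
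Since \(\langle q,\beta^\vee\rangle=0\), the reflection \(s_\beta\) transforms this into a second decomposition with the same lengths.
Evaluated at \(s'\), both must give the decomposition of the previous paragraph.

The cocharacter \(\beta^\vee\) acts non-trivially on \(\Std\) with determinant one, and its weights are constant along each string.
So some marked term \(\eta\) satisfies \(\langle\eta,\beta^\vee\rangle=-m<0\).
Then \(\eta\) and \(s_\beta\eta=\eta+m\beta\) are marked terms of strings of the same length.
Their absolute values at \(s'\) lie in the same interval \(J_0\) or \(J_1\), and \(|(\eta+\beta)(s')|\) lies between them.
\end{proof}

\begin{theo}\label{thm:main}
The morphism \(\rho|_{\GalQ}\) is associated to \(\pi\).
Any continuous semisimple morphism \(\rho':\GalQ\to\Gc(k)\) which is unramified at \(p\) with \(\rho'(\Frob_p)^{\sesi}\in p^{N/2}c_p(\pi)\) for almost all \(p\) is conjugate to it.
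\end{theo}
\begin{proof}
By Proposition \ref{pro:special} and \eqref{eq:criterion}, we have to show that \(\rho(\Hs_0)\) is trivial.
Suppose that \(\rho(u)\neq1\) for some \(u\in\Hs_0(k)\).
Then \(X=\log\rho(u)\) is a non-zero nilpotent element of \(\operatorname{Lie}\Gc'\).
So it has a non-zero component \(X_\beta\) along some root \(\beta\) of \(\Gc'\).

Take \(\eta\) as in Lemma \ref{lem:strings}.
By the representation theory of \(\mathfrak{sl}_2\), the operator \(X_\beta\) is injective on the \(\eta\)-weight space of \(\Std\).
Hence there are weights \(y,y'\in\{0,\pm e_1,\dots,\pm e_n\}\) of \(\Tc\), restricting to \(\eta\) and \(\eta+\beta\), such that \(X\) has a non-zero matrix coefficient from \(y\) to \(y'\).
Then \(\alpha=y'-y\) is a root of \(\Gc\), and the component \(X_\alpha\) of \(X\) is non-zero.

The non-zero elements of \(\{y,-y'\}\) belong to distinct pairs \(\pm e_i\), because \(\alpha\) is a root.
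Complete them to a set \(F\) by choosing in every other pair an element \(x\) with \(|x(t_0)|\geq1\).
In the case of \(J_0\), all elements of \(F\) have absolute value \(>\ell^{-1/2}\) at \(t_0\).
In the case of \(J_1\), all have absolute value \(\geq1\) except \(-y'\), whose absolute value is \(>\ell^{-1}\).
In both cases Lemma \ref{lem:fixed} gives \(Xv_F=0\).
Comparing weights, we get \(X_\alpha v_F=0\).
But \(-\alpha\) is an element of \(F\) or a sum of two elements of \(F\).
So the weight of \(v_F\) pairs to \(-1\) with \(\alpha^\vee\), and \(X_\alpha v_F\neq0\).
This is a contradiction.

For uniqueness, \v{C}ebotarev's theorem gives \(r\circ\rho'\simeq r\circ\rho\) for \(r=\spin,\Std,\simi\).
As \(\spin\) is faithful, \(\rho'\) extends to \(\Pi\), and Corollary \ref{cor:traces} applies.
\end{proof}

\section{Applications}

\subsection{Siegel modular forms}

\begin{coro}\label{cor:siegel}
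Theorem \ref{thm:A} holds.
\end{coro}
\begin{proof}
Since \(f\neq0\) has level one, \(\sum_ik_i\) is even.
An irreducible constituent \(\pi\) of the representation generated by \(f\) is a level one cuspidal representation for \(\Gbf\) which contributes to coherent cohomology in degree zero.
Its infinitesimal character is \((k_i-i)_i\), and \(c_p^{\mathrm{arith}}(f)=p^{(\sum_ik_i-N)/2}c_p(\pi)\) \cite[\S7.2]{T}.
Take \(\rho_f=\chi^{N-\sum_ik_i/2}\rho\), with \(\rho\) as in Theorem \ref{thm:main}.
\end{proof}

\subsection{Even orthogonal parameters}

\begin{theo}\label{thm:even}
Let \(\psi=\pi_1[d]\) be a level one parameter for \(\mathbf{SO}_{4m}\) whose infinitesimal character has distinct integral eigenvalues.
There is a continuous semisimple morphism \(\rho_\psi:\GalQ\to\GSpin_{4m}(k)\) of conductor one with \(\rho_\psi(\Frob_p)^{\sesi}\in p^{m/2}c_p(\psi)\) for all \(p\neq\ell\).
\end{theo}

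Its projection to \(\SO_{4m}\) gives the first part of \cite[Theorem 6]{T}.
The uniqueness statements there are deduced from existence in \cite[\S6.1]{T}.

\begin{proof}
For even \(d\) this is part of \cite[Theorem 6]{T}, so let \(d\) be odd.
Put \(n=2m\) and consider the parameter \(1\oplus\psi\) for \(\mathbf{Sp}_{2n}\), whose component group has order two.
The integers \(\tau_1,\dots,\tau_n\) form \(2m/d\) blocks of \(d\) consecutive integers.
The Adams--Johnson packet contains every discrete series whose Harish-Chandra parameter \((\pm\tau_a)_a\) has constant sign on each block.
Changing the sign on one block multiplies the value of its character at the non-trivial element of the component group by \((-1)^d=-1\) (see \cite[Appendix A]{CR}).
By the multiplicity formula, one of these discrete series occurs in the level one discrete spectrum with parameter \(1\oplus\psi\).

By \cite[\S3.4]{T} we get a level one discrete representation \(\pi\) for \(\Gbf\), with \(\pi_\infty\) in the discrete series and \(c_p(\pi)\) equal to the image of \(c_p(\psi)\).
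It is cuspidal \cite{Wal}, so Theorem \ref{thm:main} provides an associated \(\rho\).
By \cite[Theorems 5.2.1 and 6.1.1]{T}, after conjugation the projection of \(\rho\) to \(\SO_{4m+1}\) takes values in \(\SO_{4m}\).
So \(\rho\) takes values in \(\GSpin_{4m}\).
In this group, \(\rho(\Frob_p)^{\sesi}\) is conjugate to \(p^{N/2}c_p(\psi)\) or to its image under the outer automorphism \(\theta\).

By \eqref{eq:IH}, the representation \(\sigma=\sigma_{1\oplus\psi}^{\IH}\) has trace \(p^{N/2}\tr\spin^\epsilon(c_p(\psi))\) at \(\Frob_p\), for a fixed sign \(\epsilon\).
Therefore
\[ (\tr\sigma-\tr\spin^+\circ\rho)(\tr\sigma-\tr\spin^-\circ\rho)=0 \]
in the domain \(\Oc(\Pi)\).
Replacing \(\rho\) by \(\theta\circ\rho\) if necessary, we may assume that \(\tr\sigma=\tr\spin^\epsilon\circ\rho\).
Two distinct semisimple classes exchanged by \(\theta\) have different traces in \(\spin^\epsilon\).
So \(\rho(\Frob_p)^{\sesi}\in p^{N/2}c_p(\psi)\) for all \(p\).
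Since \(N=m+2m^2\), we can take \(\rho_\psi=\chi^{m^2}\rho\).
\end{proof}

\end{document}
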